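\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\usepackage[title]{appendix}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{PL and smooth structures via weak Levi-Civita connections in supercritical dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A bounded Riemannian metric of class $W^{1,2}$ has a weak Levi-Civita connection, and such metrics make sense on manifolds with no smooth structure. We show that a closed topological manifold has a PL structure if and only if it carries such a metric with square integrable curvature. More generally, in dimensions $n\geq5$, a metric with curvature in $L^p$ exists exactly when the stable tangent microbundle is a vector bundle over the $\lfloor 2p\rfloor$-skeleton. Thus there is no obstruction for $p<2$, the Kirby--Siebenmann class is the only one for $2\leq p<4$, and $p\geq n/2$ characterizes the smoothable manifolds. The main analytic step is a small curvature theorem, valid for every $p>1$ in every dimension, which produces almost isometric coordinates without branching.
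\end{abstract}

\section{Introduction}
The following conventions are in force in the whole paper.
\begin{itemize}
\item $M^n$ is a closed connected \emph{topological} manifold and $n\geq3$.
\item $1<p<\infty$ and $k=\lfloor2p\rfloor$.
\item $B_r$ is the open ball of radius $r$ about the origin of $\R^n$.
\end{itemize}
Since Uhlenbeck's work \cite{U}, it has been understood that a bound on the curvature can restore the topology which the transition maps of a weak bundle fail to carry. In the critical dimension $2p=n$, Sobolev cocycles can be smoothed and have a topological type, by the work of Shevchishin \cite{Shev}, Isobe \cite{I} and Sil \cite{Sil1}. In supercritical dimensions $2p<n$, topological singularities appear. They are part of the theory of weak connections with $L^2$ curvature of Petrache and Rivi\`ere \cite{PR}, and Sil \cite{Sil2} recovers a topological type under Morrey space hypotheses. In all these works the base is smooth.

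We ask what curvature detects when the weak cocycle is the one which defines the manifold itself. A \emph{Sobolev metric} on $M^n$ consists of an atlas with bi-Lipschitz $W^{2,2}$ coordinate changes and a Riemannian metric which is uniformly elliptic and of class $W^{1,2}$ in each chart (Definition \ref{def:metric}). This is the class of metrics in which Geroch and Traschen \cite{GT} define the curvature tensor as a distribution. The orthonormal frames form a $W^{1,2}$ principal $O(n)$-bundle, the Levi-Civita connection is an $L^2$ connection on it, and $\int|\Rm|^p$ is its $p$-Yang--Mills energy. For the usual Yang--Mills energy, the answer is the same in every dimension.

\begin{theorem}[PL structures and finite energy]\label{thm:PL}
$M^n$ admits a PL structure if and only if it carries a Sobolev metric with curvature in $L^2$.
\end{theorem}

We say that $M^n$ is \emph{$k$-smoothable} if its stable tangent microbundle reduces to a vector bundle over the $k$-skeleton (Definition \ref{def:smoothable}). Our main result settles all exponents.

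\begin{theorem}[Integrability of curvature]\label{thm:main}
Let $n\geq5$. Then $M^n$ carries a Sobolev metric with curvature in $L^p$ if and only if it is $\lfloor2p\rfloor$-smoothable. In particular, such a metric
\begin{itemize}
\item[(i)] always exists, if $p<2$;
\item[(ii)] exists exactly when $M^n$ admits a PL structure, if $2\leq p<4$;
\item[(iii)] exists exactly when $M^n$ admits a smooth structure, if $p\geq n/2$.
\end{itemize}
Assertion (iii) also holds for $n=3,4$.
\end{theorem}

The exponent in (iii) is the critical one for weak bundles, and in general it cannot be lowered. Kervaire's $10$-manifold \cite{K} is smoothable only after removing a point, so it has a metric with curvature in $L^p$ precisely for $p<5$. Assertion (i) strengthens Sullivan's theorem \cite{Su1} on Lipschitz structures, which we use. A Lipschitz structure alone provides measurable metrics, with no connection and no curvature. For early examples of Lipschitz manifolds with no PL structure see \cite{SS}. We do not decide the range $p<2$ in dimension four.

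The closest earlier criteria concern full smoothability. Shikata's \cite{Shi} requires bi-Lipschitz constants near $1$. That of Sullivan \cite{Su2} and Heinonen--Keith \cite{HKe} starts from a cotangent structure, so a vector bundle is part of the data. In Theorem \ref{thm:main} the bi-Lipschitz constants and the energy are arbitrary, and the vector bundle has to be produced. To our knowledge, no characterization of PL structures, or of the intermediate smoothing obstructions, by integrability of the curvature was known.

The ``only if'' part rests on the following local statement. It allows every $p>1$, far below the critical exponent, and appears to be new even for smooth metrics.

\begin{theorem}[Small curvature]\label{thm:eps}
Given $L\geq1$, there are $\rho,\Lambda>0$, depending only on $n$ and $L$, with the following property. For every $\varepsilon>0$ there is $\eta=\eta(n,p,L,\varepsilon)>0$ such that, if $g\in W^{1,2}(B_1)$ is a metric with
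\[
L^{-2}\leq g\leq L^2\qquad\text{and}\qquad\|\Rm\|_{L^p(B_1)}\leq\eta,
\]
then there are a $\Lambda$-Lipschitz map $h:B_\rho\to\R^n$ and a $\Lambda$-bi-Lipschitz \textbf{embedding} $f:B_\rho\to\R^n$ with
\[
\sup_{B_\rho}|h-f|\leq\varepsilon,\qquad\int_{B_\rho}|dh^Tdh-g|\leq\varepsilon .
\]
Moreover, there is an $\R^n$-valued $1$-form $\Theta\in W^{1,1}(B_\rho)$ with $|\Theta|\leq L$ and $\int_{B_\rho}(|\nabla\Theta|+|\Theta-dh|)\leq\varepsilon$, where $\nabla$ is the Levi-Civita connection of $g$.
\end{theorem}

The constant $\eta$ does not depend on the $W^{1,2}$ norm of $g$. The difficulty is the injectivity of $f$. Gauge fixing and compactness give only a branched cover, and a flat cone of angle $4\pi$ is indeed bi-Lipschitz to the plane. The same difficulty is central in \cite{Su2,HS,HKe}. Heinonen and Kilpel\"ainen \cite{HKi} exclude branching for a map of bounded length distortion in $W^{2,2}$, but our limit map comes with no second derivatives. We show instead that, before passing to the limit, the approximate coordinates degenerate only on a set of small $(n-2)$-dimensional content. A generic disc misses the image of this set and can be lifted. The gauge is built by averaging radial gauges, an idea of Tao and Tian \cite{TT}. The lifting of generic discs is borrowed from the theory of quasiregular maps \cite{MRV}.

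For the ``if'' part we remove a set of codimension $k+1$ and smooth the complement with scale invariant bounds. Such bounds are possible because the homotopy groups of $\TOP/O$ are finite. The method of reducing infinitely many local problems to finitely many follows Tukia and V\"ais\"al\"a \cite{TV}.

Section \ref{sec:prelim} contains the definitions and the results we quote. Theorem \ref{thm:eps} is proved in Section \ref{sec:small}. In Section \ref{sec:top} we prove Theorems \ref{thm:PL} and \ref{thm:main}. The two inductions which give the scale invariant bounds are carried out in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Sobolev metrics and their frame bundles}
A field of symmetric matrices $g$ is \emph{$L$-elliptic} if $L^{-2}\leq g\leq L^2$.

\begin{definition}[Sobolev metrics]\label{def:metric}
A Sobolev metric on $M^n$ consists of a finite atlas whose transition maps are locally bi-Lipschitz and of class $W^{2,2}_{loc}$, and of an $L$-elliptic metric of class $W^{1,2}_{loc}$ in each chart, for some $L$. These metrics are required to correspond almost everywhere under the transition maps.

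The Christoffel symbols $\Gamma$ are then in $L^2_{loc}$, so $\Rm=d\Gamma+\Gamma\wedge\Gamma$ is a distribution. The metric has \emph{curvature in $L^p$} if this distribution belongs to $L^p_{loc}$ in each chart.
\end{definition}

Bounded $W^{1,2}$ functions obey the product rule and the chain rule for bi-Lipschitz maps. Hence the usual transformation laws for $\nabla$ and $\Rm$ hold. In a chart we use the orthonormal coframe $\theta=\sqrt g\,dx$, which we identify with the matrix $\sqrt g$. Its connection form $A\in L^2$ takes values in $\mathfrak{so}(n)$, and
\begin{equation}\label{eq:cartan}
\nabla\theta=-A\otimes\theta,\qquad d\theta=-A\wedge\theta,\qquad F:=dA+A\wedge A=\theta\Rm\theta^{-1}.
\end{equation}
Whenever $M^n$ has a Lipschitz atlas, we fix a length metric $d$ for which the charts are locally bi-Lipschitz, and we integrate with respect to its Hausdorff measure.

\subsection{Smoothings of topological manifolds}
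A \emph{smoothing} of a manifold $X$ is a smooth structure on it. A \emph{concordance} between two smoothings is a smoothing of $X\times[0,1]$ which restricts to them at the ends. Isotopic smoothings are concordant. We write $\tau:X\to B\TOP$ for the classifying map of the stable tangent microbundle. A \emph{lift} always means a lift through the fibration $BO\to B\TOP$, whose fibre is $\TOP/O$.

\begin{definition}\label{def:smoothable}
$M^n$ is $k$-smoothable if $\tau\circ\zeta$ has a lift for every map $\zeta$ from a finite simplicial complex of dimension at most $k$ into $M^n$.
\end{definition}

It is enough to test the $k$-skeleton of a finite complex homotopy equivalent to $M^n$. We use the following four results.

\paragraph{(T1) Deformation of embeddings \cite{EK}.}
Let $K\subset U$ and $C\subset V$ be subsets of $\R^n$, with $K$ compact, $C$ closed and $U,V$ open, and let $\varepsilon>0$. There is $\delta>0$ with the following property. To each embedding $e:U\to\R^n$ with $|e-\id|<\delta$ and $e=\id$ on $U\cap V$ one can assign, continuously in $e$, an isotopy $h_t$ of $\R^n$ with $h_0=\id$, $h_1=e$ on $K$ and $|h_t-\id|<\varepsilon$. The isotopy is the identity on $C$ and outside a fixed compact subset of $U$. If $V=\emptyset$ and $e$ is locally $L$-bi-Lipschitz, then $h_1$ can be taken $L'$-bi-Lipschitz with $L'$ independent of $e$ (\cite{Su1}, \cite[Section 3]{TV}). There is no restriction on $n$.

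\paragraph{(T2) Lipschitz structures \cite{Su1}, \cite[Section 4]{TV}.}
Every manifold of dimension $n\geq5$ has a Lipschitz atlas. A homeomorphism between such Lipschitz manifolds which is locally bi-Lipschitz near a closed set $C$ can be approximated by locally bi-Lipschitz homeomorphisms which agree with it on $C$.

\paragraph{(T3) Classification \cite[Essays IV and V]{KS}.}
If $\dim X\geq5$, concordance classes of smoothings of $X$ correspond bijectively to vertical homotopy classes of lifts of $\tau$. This is natural for restriction to open sets, and holds relative to a smoothing given near a closed set. The groups $\pi_j(\TOP/O)$ are finite. They vanish for $j\leq6$, except that $\pi_3=\mathbb Z/2$. The first obstruction to a lift is the Kirby--Siebenmann class in $H^4(X;\mathbb Z/2)$, which vanishes exactly when $X$ has a PL structure.

\paragraph{(T4) Concordance implies isotopy \cite[Essay I, Theorem 4.1]{KS}.}
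Let $\dim X\geq5$, and let $\mathcal G$ be a concordance starting at $\cS$ which is the product $\cS\times[0,1]$ over a neighbourhood of a closed set $C$. Let $K$ be compact and $V$ a neighbourhood of it. There is an arbitrarily small isotopy of $X\times[0,1]$, from the identity to a homeomorphism $H$, such that $H^*\mathcal G$ is the product over a neighbourhood of $C\cup K$. The isotopy is fixed on $X\times0$, over a neighbourhood of $C$ and over $X\setminus V$.

\subsection{Two facts about Lipschitz maps}
\paragraph{Bounded distortion \cite[Chapters I and II]{R}.}
Suppose that $f$ is Lipschitz on a domain of $\R^n$, with $|df|\leq L$ and $\det df\geq L^{-n}$ almost everywhere. By Reshetnyak's theorem, $f$ is open and discrete. By the theorem of \v{C}ernavski\u{\i} and V\"ais\"al\"a, its branch set $\mathcal B_f$, where it fails to be locally injective, has topological dimension at most $n-2$. Thus $\mathcal B_f$ is closed, is nowhere dense and separates no subdomain. Off $\mathcal B_f$ the local inverses are quasiconformal, hence locally Lipschitz with constant $\Lambda_0=L^{2n-1}$.

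\paragraph{Geometric rigidity \cite{FJM}.}
If $v$ is Lipschitz on an ellipsoid, there is $Q\in SO(n)$ with $\int|dv-Q|^2\leq C\int\dist^2(dv,SO(n))$. Here $C$ depends only on $n$ and on a bound for the eccentricity.

\section{Metrics with small curvature}\label{sec:small}
\begin{notation}
In this section $g\in W^{1,2}(B_1)$ is $L$-elliptic with $\Rm\in L^p$, and $B=B_{1/2}$. The sign $\lesssim$ hides constants depending only on $n$ and $L$, and in Lemma \ref{lem:thin} also on $p$. We write $\mathcal H^{n-2}_\infty$ for Hausdorff content, and set
\[
U_j(x)=\int_B\frac{|F(y)|}{|x-y|^{n-j}}\,dy,\qquad j=1,2.
\]
\end{notation}
Both potentials have $L^1(B)$ norm $\lesssim\|F\|_{L^1(B)}$. Since $U_2$ is superharmonic,
\begin{equation}\label{eq:super}
\fint_{B(x,r)}U_2\leq U_2(x)\qquad\text{for all }x\text{ and }r.
\end{equation}

\subsection{An almost parallel coframe}
\begin{lemma}[Pointwise gauge estimate]\label{lem:gauge}
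There are an $\R^n$-valued $1$-form $\Theta\in W^{1,1}(B)$ with $|\Theta|\leq L$ and a map $h:B\to\R^n$ with Lipschitz constant $\lesssim1$ such that, almost everywhere in $B$,
\begin{equation}\label{eq:gauge}
|\nabla\Theta|\lesssim U_1,\qquad\dist(\Theta,SO(n)\theta)+|dh-\Theta|\lesssim U_2 .
\end{equation}
\end{lemma}
\begin{proof}
For a matrix valued function $\gamma$, write $D\gamma=d\gamma+A\gamma$.\smallskip

\noindent\textbf{Step 1: Averaging radial gauges.} We find $\gamma\in W^{1,1}(B)$, of operator norm at most $1$, with
\begin{equation}\label{eq:gamma}
|D\gamma|\lesssim U_1,\qquad\dist(\gamma,SO(n))\lesssim U_2 .
\end{equation}
This step concerns the connection alone. Assume first that $A$ is smooth on $\overline B$. Let $P(x,z)\in SO(n)$ be parallel transport along the segment from $z$ to $x$. The formula for a connection in radial gauge gives
\[
|D_xP(x,z)|\lesssim|x-z|\int_0^1|F(x+t(z-x))|\,dt .
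\]
Substituting $y=x+t(z-x)$, we obtain
\begin{equation}\label{eq:avg}
\fint_B|D_xP(x,z)|\,dz\lesssim\int_B|F(y)|\,|x-y|\int_{|x-y|}^1t^{-n-1}\,dt\,dy\lesssim U_1(x).
\end{equation}
In particular, for some $z_0$ the gauge $\gamma_0=P(\cdot,z_0)$ satisfies $\|D\gamma_0\|_{L^1(B)}\lesssim\|F\|_{L^1(B)}$. Define
\[
\gamma(x)=\fint_BP(x,z)\gamma_0(z)\,dz .
\]
The first bound in \eqref{eq:gamma} follows from \eqref{eq:avg}. Moreover, $|P(x,z)\gamma_0(z)-\gamma_0(x)|$ is at most the integral of $|D\gamma_0|$ over $[z,x]$. Hence $\|\gamma-\gamma_0\|_{L^1(B)}\lesssim\|F\|_{L^1(B)}$.

Put $v=\dist(\gamma,SO(n))$. The distance to $SO(n)$ is invariant under parallel transport, so $|dv|\lesssim|D\gamma|\lesssim U_1$. By the potential estimate on a convex domain and the composition rule for Riesz kernels,
\[
v(x)\lesssim\fint_Bv+\int_B\frac{U_1(y)}{|x-y|^{n-1}}\,dy\lesssim\|F\|_{L^1(B)}+U_2(x)\lesssim U_2(x).
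\]

In general, mollify $A$. We have $A\in L^2$ and $dA=F-A\wedge A\in L^1$. So the mollified connections converge in $L^2(B)$, and their curvatures and the two potentials converge in $L^1(B)$. The corresponding functions $\gamma$ are bounded and have equiintegrable gradients. A subsequence converges weakly in $W^{1,1}$ and almost everywhere, and the limit satisfies \eqref{eq:gamma}.\smallskip

\noindent\textbf{Step 2: A primitive.} Let $\Theta=\gamma^T\theta$. By \eqref{eq:cartan} and $A^T=-A$,
\[
\nabla\Theta=(D\gamma)^T\otimes\theta,\qquad d\Theta=(D\gamma)^T\wedge\theta .
\]
The second identity is where the absence of torsion enters. The averaged Poincar\'e homotopy operator $T$ of \cite[Section 4]{IL} satisfies $\Theta=dT\Theta+Td\Theta$ and $|T\omega(x)|\lesssim\int_B|\omega(y)||x-y|^{1-n}dy$. Therefore $h_0=T\Theta$ belongs to $W^{1,1}(B)$, and $|dh_0-\Theta|\lesssim U_2$.\smallskip

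\noindent\textbf{Step 3: Truncation.} By \eqref{eq:super}, the maximal function of $|dh_0|\mathbf 1_B$ is $\lesssim1+U_2$. So $h_0$ is Lipschitz, with constant $\lesssim1$, on the set of its Lebesgue points in $\{U_2\leq1\}$. Let $h$ be a Lipschitz extension from this set. Then $dh=dh_0$ almost everywhere on $\{U_2\leq1\}$. Elsewhere $|dh-\Theta|\lesssim1\leq U_2$. This proves \eqref{eq:gauge}.
\end{proof}

\subsection{The degenerate set}
\begin{lemma}\label{lem:thin}
Let $h$ be as in Lemma \ref{lem:gauge}. For $0<t<1/4$, define the $C^1$ map $u_t(x)=\fint_{B(x,t)}h$ on $B_{1/4}$. There are sets $Z_t$ such that
\[
\det du_t>0\quad\text{and}\quad|(du_t)^{-1}|\leq2L\qquad\text{on }B_{1/4}\setminus Z_t,
\]
and $\limsup_{t\to0}\mathcal H^{n-2}_\infty(Z_t)\lesssim\|F\|_{L^p}^p$.
\end{lemma}
\begin{proof}
For a small $\sigma=\sigma(n,L)$, let $Z_t=Z'\cup Z_t''\subset B_{1/4}$, where
\[
Z'=\{U_2>\sigma\},\qquad Z_t''=\Big\{x:\ t^2\fint_{B(x,t)}|\partial g|^2>\sigma\Big\}.
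\]
Let $x\notin Z_t$, and let $\theta_0$ be the mean of $\theta$ on $B(x,t)$. It is symmetric, with eigenvalues in $[L^{-1},L]$. By \eqref{eq:gauge}, \eqref{eq:super}, the bound on $dh$ and Poincar\'e's inequality,
\[
\fint_{B(x,t)}\dist^2(dh,SO(n)\theta_0)\lesssim\sigma .
\]
Apply geometric rigidity to $h\circ\theta_0^{-1}$. It shows that $du_t(x)=\fint_{B(x,t)}dh$ is within $C\sqrt\sigma$ of $SO(n)\theta_0$. This gives the first assertion if $\sigma$ is small.

Suppose that $\int_{B(x,r)\cap B}|F|^p\leq\lambda^pr^{n-2}$ for all $r\leq1$. H\"older's inequality on dyadic annuli then gives
\[
U_2(x)\lesssim\lambda\sum_{j\geq0}2^{-j(2-2/p)}\lesssim\lambda,
\]
because $p>1$. Take $\lambda$ to be a small multiple of $\sigma$. Every point of $Z'$ is then the centre of a ball on which the supposed inequality fails. Vitali's lemma yields $\mathcal H^{n-2}_\infty(Z')\lesssim\|F\|_{L^p}^p$.

Finally, take a maximal disjoint family of balls of radius $t$ centred in $Z_t''$. Let $N$ be their number and $E$ their union. Then $Nt^{n-2}\lesssim\int_E|\partial g|^2$. It follows that $|E|\lesssim t^2\|\partial g\|_{L^2}^2\to0$, and therefore $Nt^{n-2}\to0$. The doubled balls cover $Z_t''$.
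\end{proof}

\subsection{Absence of branching}
\begin{proof}[Proof of Theorem \ref{thm:eps}]
Let $g_\nu$ be $L$-elliptic $W^{1,2}$ metrics on $B_1$ whose curvatures tend to zero in $L^p$. It suffices to show that the conclusion holds for all large $\nu$ in some subsequence.\smallskip

\noindent\textbf{Step 1: The limit map.} Take $\Theta_\nu$ and $h_\nu$ from Lemma \ref{lem:gauge}, with $h_\nu(0)=0$. By \eqref{eq:gauge},
\[
\int_B\big(|\nabla\Theta_\nu|+|\Theta_\nu-dh_\nu|+\dist(dh_\nu,SO(n)\theta_\nu)\big)\to0 .
\]
As $dh_\nu$ is bounded, also $dh_\nu^Tdh_\nu-g_\nu\to0$ in $L^1$. Along a subsequence, $h_\nu\to f$ uniformly. Lower semicontinuity of the norm and weak continuity of the Jacobian give $|df|\leq L$ and $\det df\geq L^{-n}$.

Lemma \ref{lem:thin}, applied with a small $t$ depending on $\nu$, gives uniformly Lipschitz $C^1$ maps $u_\nu$ which converge uniformly to $f$ on $B_{1/4}$. They satisfy $\det du_\nu>0$ and $|(du_\nu)^{-1}|\leq2L$ outside sets $Z_\nu$ with $\mathcal H^{n-2}_\infty(Z_\nu)\to0$.\smallskip

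\noindent\textbf{Step 2: A generic disc.} Suppose that $b\in\mathcal B_f\cap B_{1/4}$. Fix $r>0$ with $\overline B(b,(3+4L^2)r)\subset B_{1/4}$. The map $f$ is open and is not injective on $B(b,r)$, and $\mathcal B_f$ is closed and nowhere dense. So there are distinct points $y,z\in B(b,r)\setminus\mathcal B_f$ with $f(y)=f(z)$. Join them by a polygonal path $c:[0,1]\to B(b,r)\setminus\mathcal B_f$. The loop $\beta=f\circ c$ is contracted by the Lipschitz homotopy
\[
H(s,t)=(1-t)\beta(s)+t\beta(0),\qquad|\partial_tH|\leq2Lr .
\]
Let $\Delta$ be the image of $H$. For $\delta\leq1$, the $\delta$-neighbourhood of $\Delta$ has volume at most $C_H\delta^{n-2}$. Hence the set of $\xi\in\R^n$ for which $\Delta+\xi$ meets $u_\nu(Z_\nu)$ has outer measure tending to zero. Choose $\xi_\nu\to0$ outside this set. Every preimage under $u_\nu$ of a point of $\Delta+\xi_\nu$ then lies outside $Z_\nu$.\smallskip

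\noindent\textbf{Step 3: Lifting the disc.} Choose $0<a<\min(r,|y-z|/2)$ so that $f$ is injective on each ball $\overline B(c(s),a)$. For large $\nu$ and all $s$, the degree of $u_\nu$ on $B(c(s),a)$ at the value $\beta(s)+\xi_\nu$ equals that of $f$ at $\beta(s)$, which is $\pm1$. All preimages have positive Jacobian, so there is exactly one in this ball. Call it $c_\nu(s)$. By uniqueness $c_\nu$ is continuous, and by the choice of $a$ we have $c_\nu(0)\neq c_\nu(1)$.

Now lift each segment $t\mapsto H(s,t)+\xi_\nu$ through $u_\nu$, starting at $c_\nu(s)$. The map $u_\nu$ is a local diffeomorphism at every point reached, and the lift has speed at most $4L^2r$. It therefore stays in $\overline B(b,(3+4L^2)r)$ and exists for all $t\in[0,1]$. The lifts are unique and depend continuously on $s$. The homotopy $H$ is constant on the union of the sides $s=0$, $t=1$ and $s=1$, so its lift is constant there too. This gives $c_\nu(0)=c_\nu(1)$, a contradiction.\smallskip

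\noindent\textbf{Step 4: Conclusion.} Thus $f$ is a local homeomorphism on $B_{1/4}$, with $\Lambda_0$-Lipschitz local inverses. Lifting segments issuing from $0$ defines a $\Lambda_0$-Lipschitz right inverse $\sigma$ of $f$ on the ball of radius $1/(4\Lambda_0)$, with $\sigma(0)=0$. If $\rho=1/(4L\Lambda_0)$, this ball contains $f(B_\rho)$. The set where $\sigma\circ f=\id$ is open and closed in $B_\rho$, so it is all of $B_\rho$. Hence $f$ is a bi-Lipschitz embedding of $B_\rho$, and Step 1 gives the stated estimates for large $\nu$.
\end{proof}

\section{Topology of manifolds with $L^p$ curvature}\label{sec:top}
\subsection{Smoothing almost isometric cocycles}
The next lemma is of the kind used in finiteness theorems in Riemannian geometry. It requires only uniform closeness, and it holds in dimension four.

\begin{lemma}\label{lem:cocycle}
Given $J$, there is $\epsilon=\epsilon(n,J)>0$ with the following property. Let $\psi_i:W_i\to\R^n$ be finitely many charts of a topological manifold, with $\psi_i(W_i)\supset B_{10}$, and put $U_i=\psi_i^{-1}(B_{10})$. Assume that each $U_i$ meets at most $J$ others. Assume also that, whenever $U_i\cap U_j\neq\emptyset$, we have $U_j\subset W_i$ and
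\[
|\psi_i-I_{ij}\psi_j|\leq\epsilon\quad\text{on }W_i\cap W_j
\]
for a Euclidean isometry $I_{ij}$. Then $\bigcup_i\psi_i^{-1}(B_1)$ is smoothable.
\end{lemma}
\begin{proof}
We write $o(1)$ for quantities which tend to zero with $\epsilon$, for fixed $n$ and $J$. Colour the indices with $1,\dots,J+1$, so that sets $U_i$ of one colour are disjoint. Let $b=1/(J+1)$ and $r_m=5-3mb$. We prove the following by induction on $m$. For each $j$ of colour at most $m$, there is a homeomorphism $h_j=\id+o(1)$ of $\R^n$ such that the charts $\tilde\psi_j=h_j\psi_j$, restricted to $\tilde\psi_j^{-1}(B_{r_m})$, have smooth transition maps which are $o(1)$-close in $C^1$ to the corresponding isometries. Since $r_{J+1}=2$, this proves the lemma.

Let $i$ have colour $m+1$. Below, $j$ and $l$ range over the indices of colour at most $m$ whose sets $U_j,U_l$ meet $U_i$. If there are none, take $h_i=\id$. Otherwise put $V_j^t=\tilde\psi_j^{-1}(B_{r_m-tb})$ and $O^t=\bigcup_jV_j^t$. Fix a smooth $\chi\geq0$, compactly supported in $B_{r_m}$ and equal to $1$ on $B_{r_m-b}$. On $O^1$ define
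\[
\Psi=\frac{\sum_l\chi(\tilde\psi_l)\,I_{il}\tilde\psi_l}{\sum_l\chi(\tilde\psi_l)}=\psi_i+o(1).
\]
If $U_j$ meets $U_l$, then $U_j\subset W_i\cap W_l$, so $I_{il}I_{lj}=I_{ij}+o(1)$ on $B_{10}$. It follows that $\Psi\tilde\psi_j^{-1}$ is smooth and $o(1)$-close in $C^1$ to $I_{ij}$ on $B_{r_m-b}$. In particular, $\Psi$ is injective on each $V_j^1$.

Since $\psi_i\tilde\psi_j^{-1}=I_{ij}+o(1)$, degree theory shows that $\psi_i(V_j^t)$ contains the $b/2$-neighbourhood of $\psi_i(V_j^{t+1})$, for $t=1,2$. Suppose that $x\in V_j^2$, $y\in O^2$ and $\Psi(x)=\Psi(y)$. Then $\psi_i(y)=\psi_i(x)+o(1)$, so $y\in V_j^1$, and so $y=x$. Thus $e=\Psi\psi_i^{-1}$ is an embedding of $\psi_i(O^2)$ which is $o(1)$-close to the inclusion.

Apply (T1) to $e$, with a compact set containing $\psi_i(O^3)$ and a neighbourhood of it inside $\psi_i(O^2)$. These sets can be built from the cubes of a fixed grid in $B_{40}$, so only finitely many cases of (T1) occur. We obtain $h_i=\id+o(1)$ with $h_i\psi_i=\Psi$ on $O^3$. This completes the induction.
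\end{proof}

\subsection{Smoothing near a skeleton}
\begin{proposition}\label{prop:nec}
If $M^n$ carries a Sobolev metric with curvature in $L^p$, then it is $k$-smoothable. If $2p\geq n$, then it is smoothable.
\end{proposition}
\begin{proof}
Constants may depend on the metric and the atlas, but not on the small radius $r$. Increase $L$ so that every sufficiently small ball lies in an $L$-bi-Lipschitz chart. Let
\[
G_r=\Big\{x:\ \int_{B(x,r)}|\Rm|^p\leq\eta_0r^{n-2p}\Big\}.
\]

\noindent\textbf{Step 1: $G_r$ has a smoothable neighbourhood.} Let $\varepsilon>0$. For $x\in G_r$, rescale a coordinate ball of radius $r/L$ about $x$ to $B_1$. If $\eta_0$ is small in terms of $\varepsilon$, Theorem \ref{thm:eps} gives $f_x,h_x,\Theta_x$, and we may assume that $f_x$ vanishes at $x$. We regard them as defined near $x$ in $M^n$, with lengths measured in units of $r/L$. Fix $c>0$, depending only on $n$ and $L$, so small that the following holds. If $x,y\in G_r$ and $d(x,y)<cr$, then both triples are defined on a coordinate ball which contains $W_x=B(x,cr)$.

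On this ball consider the matrix of inner products $Q=\Theta_yg^{-1}\Theta_x^T$. Since $\nabla g=0$, we have $|dQ|\leq C(|\nabla\Theta_x|+|\nabla\Theta_y|)$. Both coframes are orthonormal up to $C\varepsilon$ in $L^1$. Hence $Q^TQ-1$ and $Q\Theta_x-\Theta_y$ are $O(\varepsilon)$ in $L^1$. By Poincar\'e's inequality, $Q$ is within $C\varepsilon$ in $L^1$ of a constant $Q_0\in O(n)$. Consequently $\|dh_y-Q_0dh_x\|_{L^1}\leq C\varepsilon$. Poincar\'e's inequality again, together with the Lipschitz bounds, gives an isometry $I$ with
\[
\sup_{W_x}|f_y-If_x|\leq C\varepsilon^{1/(n+1)} .
\]

Put $\psi_x=\lambda f_x$, where $\lambda=\lambda(n,L)$ is so large that $\psi_x(B(x,cr/3))\supset B_{10}$. Choose $c'=c'(n,L)$ with $\psi_x(B(x,c'r))\subset B_1$, and take a maximal $c'r$-separated subset of $G_r$. The corresponding charts have overlap at most $J(n,L)$. For a suitable $\varepsilon$, independent of $r$, they satisfy the hypotheses of Lemma \ref{lem:cocycle}. This fixes $\eta_0$ and proves the claim.\smallskip

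\noindent\textbf{Step 2: The complement is small.} Take a maximal disjoint family of balls of radius $r$ centred outside $G_r$. Let $N_r$ be their number and $E_r$ their union. Then
\[
\eta_0N_rr^{n-2p}\leq\int_{E_r}|\Rm|^p .
\]
Thus $|E_r|\leq Cr^{2p}\to0$, and therefore
\begin{equation}\label{eq:count}
N_rr^{n-2p}\to0 .
\end{equation}
The doubled balls cover $M^n\setminus G_r$. If $2p\geq n$, then $N_r=0$ for small $r$, and $M^n$ is smoothable.\smallskip

\noindent\textbf{Step 3: General position.} Let $\zeta:Z\to M^n$ be a map from a finite complex of dimension at most $k$. After a homotopy it is Lipschitz \cite{LV}. Choose Lipschitz cutoff functions $\chi_1,\dots,\chi_m$, each supported in a chart, such that the interiors of the sets $\{\chi_\alpha=1\}$ cover $M^n$. Let $\Phi_\xi$ be the composition of the $m$ maps given in these charts by $x\mapsto x+\chi_\alpha(x)\xi_\alpha$. Here the vectors $\xi_\alpha$ are independent and uniformly distributed in a fixed small ball.

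The maps $\Phi_\xi$ are uniformly bi-Lipschitz and homotopic to the identity. For each $x$ there is an index $\alpha$ such that $\Phi_\xi(x)$ is a uniformly bi-Lipschitz function of $\xi_\alpha$ when the other vectors are fixed. So $\Phi_\xi(x)$ lies in a given ball of radius $3r$ with probability at most $Cr^n$.

Cover $Z$ by $Cr^{-k}$ sets whose images under every $\Phi_\xi\zeta$ have diameter less than $r$. The probability that $\Phi_\xi\zeta(Z)$ leaves $G_r$ is then at most $CN_rr^{n-k}$. This tends to zero by \eqref{eq:count}, as $k\leq2p$. Hence $\zeta$ is homotopic to a map into a smoothable open set, and $\tau\circ\zeta$ has a lift.
\end{proof}

\subsection{Construction of the metrics}
A complete separable metric space $X$ has \emph{bounded geometry} if, for some $a$ and $L$, each ball of radius $a$ is $L$-bi-Lipschitz to an open subset of $\R^n$.

\begin{definition}[Uniform smoothings]
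A smoothing of such a space is \emph{uniform along $C\subset X$} if, for some $a>0$, it has charts $\psi_x:B(x,a)\to\R^n$, $x\in C$, with $\psi_x(x)=0$ and the following two properties. The charts are bi-Lipschitz with a common constant. The derivatives of each order of their transition maps have a common bound. We regard these charts as part of the data. A smoothing is \emph{uniform} if it is uniform along $X$.

A diffeomorphism between uniform smoothings is \emph{uniform} if, in these charts, the derivatives of each order of the map and of its inverse are bounded.
\end{definition}

The following result is proved in Appendix \ref{app}.

\begin{proposition}[Smoothing with bounds]\label{prop:uniform}
Let $X$ have bounded geometry and dimension $n\geq5$.
\begin{itemize}
\item[(a)] Every smoothing of $X$ is isotopic to a uniform one.
\item[(b)] If $\cS,\cS'$ are concordant uniform smoothings and $\varepsilon>0$, there is a uniform diffeomorphism $(X,\cS)\to(X,\cS')$ which moves every point by less than $\varepsilon$.
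\end{itemize}
\end{proposition}

We apply it to the following spaces. Let $w\geq0$ be a Lipschitz function on a closed Lipschitz manifold, and give $X_w=\{w>0\}$ the metric
\[
d_w(x,y)=\min\Big(1,\ \inf\int\frac{ds}{w}\Big),
\]
where the infimum is over paths in $X_w$ from $x$ to $y$. For a small fixed $c$, the function $w$ is comparable to $w(x)$ on $B(x,cw(x))$. So $d_w$ is comparable to $d/w(x)$ there, and $X_w$ has bounded geometry.

\begin{proposition}\label{prop:suff}
If $n\geq5$ and $M^n$ is $k$-smoothable, then $M^n$ carries a Sobolev metric with curvature in $L^p$.
\end{proposition}
\begin{proof}
By (T2), $M^n$ has a finite atlas of bi-Lipschitz charts $\varphi_\alpha:U_\alpha'\to\R^n$. Choose open covers $V_\alpha\subset\subset U_\alpha\subset\subset U_\alpha'$.\smallskip

\noindent\textbf{Step 1: The singular sets.} Embed $M^n$ in some $\R^m$, $m>k$, by an injective Lipschitz map, and let $\pi$ be a continuous retraction of a neighbourhood onto $M^n$. Take a cubical grid in $\R^m$. Let $Y$ be the union of the closed cubes which meet $M^n$, and $Y_\alpha$ the union of those which meet $U_\alpha$. If the grid is fine, then $\pi$ is defined on $Y$ and $\pi(Y_\alpha)\subset U_\alpha'$.

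Let $D_j$ be the dual skeleton of codimension $j+1$. It consists of the points with at least $j+1$ coordinates halfway between grid values. Removing $D_j$ from a union of closed cubes leaves a set which deformation retracts onto the $j$-skeleton of that union. Since $k\geq2$, we have $D_k\subset D_2$. On $M^n$ put
\[
w=\dist(\cdot,D_k),\qquad w'=\dist(\cdot,D_2)\leq w .
\]
The periodic function $\dist(\cdot,D_j)^{-q}$ is locally integrable for $q<j+1$, and $2p<k+1$. By Fubini's theorem we can translate the grid so that
\begin{equation}\label{eq:weights}
\int_{M^n}w^{-2p}<\infty,\qquad\int_{M^n}(w')^{-s}<\infty\quad\text{for all }s<3 .
\end{equation}

\noindent\textbf{Step 2: The metric.} By hypothesis, $\tau\circ\pi$ has a lift over the $k$-skeleton of $Y$, hence over $Y\setminus D_k$. Restrict this lift to $X_w=M^n\setminus D_k$. By (T3) and Proposition \ref{prop:uniform}(a), it is represented by a uniform smoothing $\cS$ of $(X_w,d_w)$, with charts $\psi_x$.

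Take a smooth cutoff function $\chi\geq0$ which is supported near the origin and positive there, and a sufficiently fine maximal separated set $\{x_j\}$ in $X_w$. Define
\[
g=\sum_jw(x_j)^2\,\chi(\psi_{x_j})\,\psi_{x_j}^*g_{\mathrm{Eucl}} .
\]
In the chart $\psi_x$, the metric $w(x)^{-2}g$ is uniformly elliptic and has bounded derivatives. Hence
\begin{equation}\label{eq:curv}
|\Rm|\leq Cw^{-2}\quad\text{on }X_w .
\end{equation}

\noindent\textbf{Step 3: The charts.} Let $w_\alpha=\min(w',d(\cdot,M^n\setminus U_\alpha))$, so that $X_{w_\alpha}=U_\alpha\setminus D_2$. This space has two uniform smoothings. One is given by the rescaled and translated charts $\varphi_\alpha/w_\alpha(x)$. The other is $\cS$, with the charts $(w(x)/w_\alpha(x))\psi_x$. The latter satisfy the required bounds because $w_\alpha\leq w$.

The two smoothings are concordant. Indeed, the chart $\varphi_\alpha$ gives a lift of $\tau$ over $U_\alpha'$, and so a second lift of $\tau\circ\pi$ over $Y_\alpha\setminus D_2$. This set has the homotopy type of a $2$-complex, and $\TOP/O$ is $2$-connected. So the two lifts are vertically homotopic there, hence also over $U_\alpha\setminus D_2$, and (T3) applies.

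Proposition \ref{prop:uniform}(b) now gives a uniform diffeomorphism $f_\alpha$ of $X_{w_\alpha}$, from $\cS$ to the smoothing of $\varphi_\alpha$, close to the identity in $d_{w_\alpha}$. In the metric $d$, it is locally bi-Lipschitz with a uniform constant, and $d(f_\alpha(x),x)\leq Cw_\alpha(x)$. Extended by the identity, it is therefore a homeomorphism of $M^n$. It is Lipschitz, as one sees by splitting a geodesic at its first and last points outside $X_{w_\alpha}$. The same holds for its inverse.

Our atlas consists of the bi-Lipschitz charts $\tilde\varphi_\alpha=\varphi_\alpha\circ f_\alpha$ on $V_\alpha$. On $V_\alpha$ we have $w_\alpha\geq cw'$. Off the null set $\{w'=0\}$, the expression of $g$ in these charts is smooth and uniformly elliptic, and
\begin{equation}\label{eq:bounds}
|\partial g|\leq C/w',\qquad|\partial^2(\tilde\varphi_\beta\circ\tilde\varphi_\alpha^{-1})|\leq C/w' .
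\end{equation}

\noindent\textbf{Step 4: No singular part.} Let $\zeta_t=\min(1,(w'/t-1)_+)$. For any function $v$ with $|v|\leq C/w'$, \eqref{eq:weights} gives
\[
\int|v|\,|\partial\zeta_t|\leq C\int_{\{w'\leq2t\}}(w')^{-2}\to0\qquad\text{as }t\to0 .
\]
So, after multiplying test functions by $\zeta_t$, we may integrate by parts against $v$ with no contribution from $\{w'=0\}$. Apply this to the components of $g$ and to the first derivatives of the transition maps. By \eqref{eq:bounds} and \eqref{eq:weights}, they belong to $W^{1,s}$ for all $s<3$. Thus $g$ is a Sobolev metric. Next apply it to the Christoffel symbols. We find that the distribution $d\Gamma+\Gamma\wedge\Gamma$ equals the pointwise curvature, which is in $L^p$ by \eqref{eq:curv} and \eqref{eq:weights}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:PL}]
The equivalence in Theorem \ref{thm:main} follows from Propositions \ref{prop:nec} and \ref{prop:suff}. By (T3), every manifold is $3$-smoothable, which gives (i). For $4\leq k\leq7$, the only obstruction over the $k$-skeleton is the restriction of the Kirby--Siebenmann class. Restriction to this skeleton is injective on $H^4$, which gives (ii). Assertion (iii) follows in every dimension from Proposition \ref{prop:nec}.

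Theorem \ref{thm:PL} is contained in (ii) if $n\geq5$. For $n\leq4$ it follows from (iii), since in these dimensions a manifold has a PL structure if and only if it is smoothable.
\end{proof}

\begin{remark}
The metrics constructed above are of class $W^{1,s}$, in an atlas of class $W^{2,s}$, for all $s<3$. Theorems \ref{thm:PL} and \ref{thm:main} therefore remain true if the exponent $2$ in Definition \ref{def:metric} is replaced by any $s\in[2,3)$.
\end{remark}

\begin{appendices}
\section{Smoothing with uniform bounds}\label{app}
We first isolate the use of the finiteness of $\pi_j(\TOP/O)$.

\begin{lemma}[Finitely many local models]\label{lem:finite}
Let $W\subset\R^m$ be open, $m\geq5$. Let $K\subset W$ be compact, and let $C\subset W$ be closed in $W$. Consider a family of smoothings of $W$ which all agree on one open neighbourhood $V$ of $C$. There is a finite subfamily such that each member of the family, after an isotopy with compact support in $W\setminus C$, agrees near $K$ with a member of the subfamily.
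\end{lemma}
\begin{proof}
Choose a compact polyhedron $P\subset W$ with $K$ in its interior, and a subpolyhedron $P'\subset V$ which is a neighbourhood of $C\cap P$ in $P$. The smoothings give lifts over $P$ which agree on $P'$. By obstruction theory and (T3), there are finitely many such lifts up to vertical homotopy relative to $P'$. Choose one smoothing for each class which occurs. Two smoothings of the same class are concordant over the interior of $P$, relative to $C$. Now apply (T4), with support in a compact neighbourhood of $K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uniform}]\leavevmode\smallskip

\noindent\textbf{Step 1: The scheme of both inductions.} Using a maximal separated set, choose uniformly bi-Lipschitz open embeddings $\kappa_i:B_{10}\to X$, with small images, such that the sets $\kappa_i(\overline B_1)$ cover $X$ and the images have bounded overlap. Colour the indices with finitely many colours, so that images of one colour are disjoint. We treat one colour at a time. Let $C$ be the union of the sets $\kappa_i(\overline B_1)$ of the earlier colours. The induction hypothesis will hold on a neighbourhood of $C$ of fixed radius.

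Fix $b<1/100$, small compared with this radius. For $i$ of the current colour, let $Q_i$ be the union of the closed cubes which meet $\kappa_i^{-1}(C)\cap\overline B_9$, in a fixed grid of cubes of diameter $b$. To \emph{sort} the indices means to divide them into finitely many classes and to work in one class. After sorting, $Q_i=Q$ does not depend on $i$. Let $N_j$ be the open $jb$-neighbourhood of $Q$. The induction hypothesis holds on $N_{10}$.

All changes will be supported in the sets $\kappa_i(B_8\setminus N_3)$. They can thus be made for all $i$ at once, and they leave untouched a neighbourhood of $C$ of fixed radius. By sorting, we can also make the members of a precompact family as close as we wish to a reference member, to which we give the index $0$. The closeness required below depends only on $Q$, $b$ and the bounds already obtained.\smallskip

\noindent\textbf{Step 2: Proof of (a).} Suppose that $\cS$ is uniform along $C$, and put $\cS_i=\kappa_i^*\cS$.\smallskip

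\noindent\textbf{Step 2a: Making the data agree near $Q$.} Cover $\overline N_9$ by finitely many small Euclidean balls. For each $i$, the double of the $l$-th ball lies in one of the given charts, say $\psi_l^i$. By the Arzel\`a--Ascoli theorem, after sorting, $\psi_l^i$ is uniformly close to $\psi_l^0$, and the corresponding transition maps are close in $C^1$. The maps $(\psi_l^i)^{-1}\psi_l^0$ are then close to the identity. In the given charts they are $C^1$-close to one another on overlaps. Patch them with cutoff functions, as in the proof of the Cheeger--Gromov compactness theorem \cite[Chapter 11]{P}. We obtain smooth embeddings
\[
e_i:(N_8,\cS_0)\to(B_{10},\cS_i)
\]
close to the inclusion. In the given charts, the derivatives of each order of $e_i$ and $e_i^{-1}$ are bounded independently of $i$. In particular, the $e_i$ are locally bi-Lipschitz with a common constant.

By (T1) there are uniformly bi-Lipschitz homeomorphisms $h_i$ of $B_{10}$ with $|h_i-\id|<b$ and $h_i=e_i$ on $N_7$. The smoothings $h_i^*\cS_i$ all equal $\cS_0$ on $N_7$.\smallskip

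\noindent\textbf{Step 2b: Extending over the ball.} Apply Lemma \ref{lem:finite} in $B_3$, relative to $\overline N_6$, with $K=\overline B_2$. After isotopies and sorting, the smoothings $h_i^*\cS_i$ agree on $B_2$ with a single smoothing $\mathcal T$. The identity map from the Euclidean ball $B_2$ to $(B_2,\mathcal T)$ is locally bi-Lipschitz on $N_6\cap B_2$. Approximate it by (T2), relative to $\overline N_5$, and apply (T1). This gives one more isotopy, compactly supported in $B_2\setminus N_4$, after which the charts of $\mathcal T$ are locally bi-Lipschitz near $\overline B_{3/2}$. Fix finitely many such charts $\phi$ which cover $\overline B_{3/2}$, each relatively compact in a larger one.

Let $q_i$ be the end map of the combined isotopy, so that $q_i^*h_i^*\cS_i=\mathcal T$ on $B_2$. It is supported in $B_3\setminus N_4$. Replace $\cS_i$ by its pullback under $h_iq_ih_i^{-1}$. This map is isotopic to the identity with support in $B_4\setminus N_3$.

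The maps $\phi\circ h_i^{-1}$ are uniformly bi-Lipschitz charts of the new smoothing, and they cover $B_{5/4}$. Their mutual transition maps do not depend on $i$. On $N_2$ they equal $\phi\circ e_i^{-1}$, so their transition maps with the old charts have uniform bounds there. The new smoothing is therefore uniform along $C\cup\bigcup_i\kappa_i(\overline B_1)$. After the last colour we obtain (a).\smallskip

\noindent\textbf{Step 3: Proof of (b).} Now take the $\kappa_i$ to be inverses of rescaled charts of $\cS$. Choose their images and $\varepsilon$ so small that the $\varepsilon$-neighbourhood of each image lies in one of the given charts of $\cS'$. The induction hypothesis is that we have a homeomorphism $f$ of $X$ and a concordance $\mathcal G$ from $\cS$ to $f^*\cS'$ such that
\begin{itemize}
\item[(H1)] $f$ and $f^{-1}$ are uniformly continuous, and $\sup_xd(f(x),x)<\varepsilon$;
\item[(H2)] on a neighbourhood of $C$ of fixed radius, $f$ is a uniform diffeomorphism onto its image and $\mathcal G$ is the product.
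\end{itemize}
We start with $C=\emptyset$ and $f=\id$. Using collars, extend $\mathcal G$ to $X\times\R$, as a product for $t\leq0$ and for $t\geq1$, keeping (H2). Let $f_i:B_{10}\to\R^n$ be the expression of $f$ in the charts, normalized by $f_i(0)=0$.\smallskip

\noindent\textbf{Step 3a: Normalizing the maps.} By (H1), the $f_i$ form a precompact family of embeddings. By (H2), they and their inverses have bounded derivatives over $N_{10}$. After sorting, $f_i$ is uniformly close to $f_0$, and $C^1$-close on $N_9$. Take a cutoff function $\chi$, supported in $f_0(N_9)$ and equal to $1$ on $f_0(N_8)$. Then
\[
q_i=\id+\chi\,(f_if_0^{-1}-\id)
\]
is a diffeomorphism of $\R^n$ which is $C^1$-close to the identity, with derivatives of each order bounded independently of $i$.

The embeddings $f_i^{-1}q_if_0$ of $B_7$ are close to the inclusion, and equal to it on $N_8\cap B_7$. By (T1) there are small isotopies $h_{i,t}$, supported in $B_7\setminus N_7$, with $h_{i,1}=f_i^{-1}q_if_0$ on $B_6$. These embeddings form a precompact family. By the continuity in (T1), the maps $h_{i,1}$ and their inverses are therefore equicontinuous. Replace $f_i$ by $f_ih_{i,1}$, and insert the isotopy into $\mathcal G$ for $1\leq t\leq2$. Conditions (H1) and (H2) persist, and now
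\begin{equation}\label{eq:normal}
f_i=q_if_0\quad\text{on }B_6,
\end{equation}
where $f_0$ still denotes the original reference map.\smallskip

\noindent\textbf{Step 3b: Straightening the concordances.} Let $\mathcal G_i$ be the smoothing of $B_6\times\R$ induced by $\mathcal G$. By \eqref{eq:normal} and the smoothness of $q_i$, all the $\mathcal G_i$ agree for $t>2$. They also agree for $t<0$ and over $N_7$. Apply Lemma \ref{lem:finite} in dimension $n+1$, with $K=\overline B_5\times[-1,3]$, relative to
\[
(\overline N_6\times\R)\cup\{t\leq-1\}\cup\{t\geq3\}.
\]
After isotopies, which do not change the ends, and after sorting, the $\mathcal G_i$ coincide on $B_5\times\R$.

Apply (T4) once to this common concordance on $B_5\times[-2,4]$, relative to $\overline N_5$, with $K=\overline B_2$ and $V=B_3$. We obtain an arbitrarily small homeomorphism $H$, independent of $i$. Let $H_1$ be its restriction to the top face. Replace $\mathcal G_i$ by $H^*\mathcal G_i$, and $f_i$ by $f_iH_1$. The new concordance is the product near $\overline B_2$. So $f_0H_1$ is a smooth embedding near $\overline B_2$, and the new map there is $q_i\circ(f_0H_1)$. Its derivatives, and those of its inverse, are bounded independently of $i$.

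Only finitely many maps $H$ occur, so (H1) persists. Condition (H2) now holds for $C\cup\bigcup_i\kappa_i(\overline B_1)$. After the last colour, $f$ is the required diffeomorphism.
\end{proof}
\end{appendices}

\end{document}
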